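# Low density asymptotics of the largest Lyapunov exponent of hard balls and pulled kinetic fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the deterministic motion of $N$ elastic balls in a torus of dimension $d\ge2$, at equilibrium. We prove that the largest Lyapunov exponent, divided by the logarithm of the inverse density, converges when the density tends to zero and then $N$ tends to infinity. The limit is the minimal speed of a travelling front for a linear Boltzmann operator. This establishes Krylov's law with the constant predicted by van Zon, van Beijeren, Dellago and Dorfman. The main step shows, through Yomdin–Gromov parametrizations, that cancellations in the linearized flow have vanishing frequency. The exponent is then governed by the longest chain of collisions, whose growth rate we compute.

## 1 Introduction

We consider $N$ balls of diameter $a$ in the torus $\mathbb T=\mathbb R^d/L\mathbb Z^d$, $d\ge2$. They move freely, $\dot q_i=v_i$, and collide elastically:
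$$v_i'=v_i-(u\cdot\omega)\omega,\qquad v_j'=v_j+(u\cdot\omega)\omega\qquad\text{when } q_i-q_j=a\omega. \tag{1.1}$$
Here $\omega\in S^{d-1}$ and $u=v_i-v_j$. We choose the unit of length so that $L^d=Na^{d-1}$. The mean free path is then of order one, and $a=Na^d/L^d$ is the reduced density. The initial state has the invariant law $\mathbb P$: positions are uniform without overlap, and velocities are independent with the standard Gaussian density $M$. There is no other randomness. The largest Lyapunov exponent of the flow $\Phi_t$ is
$$\lambda=\lim_{t\to\infty}t^{-1}\log\|D\Phi_t\|.$$

We prove that $\lambda\sim c_*|\log a|$ as $a\to0$ and then $N\to\infty$. To define $c_*$, let $(v',v_*')$ be the image of $(v,v_*)$ by (1.1), and put
$$\nu(v)=\iint(u\cdot\omega)_-M(v_*)\,d\omega\, dv_*,\qquad Kf(v)=\iint\big(f(v')+f(v_*')\big)(u\cdot\omega)_-M(v_*)\,d\omega\, dv_*.$$
With the scalar product of $L^2(M)$,
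$$\Lambda(\theta)=\sup_{0\ne f\in L^2(\nu M)}\frac{\langle f,(e^\theta K-\nu)f\rangle}{\langle f,f\rangle},\qquad c_*=\inf_{\theta>0}\frac{\Lambda(\theta)}{\theta}.\tag{1.2}$$
Let $\bar\nu=\int\nu M$ be the mean collision frequency. The choice $f=1$ gives $\Lambda(\theta)\ge(2e^\theta-1)\bar\nu$, hence $c_*>4.31\,\bar\nu$.

**Connection with kinetic theory.** Krylov [14] predicted that $\lambda$ is of order $\bar\nu|\log a|$. Stoddard and Ford [20] proposed a prefactor $\log N$. Van Zon, van Beijeren and Dellago [23] argued instead that the prefactor converges to the speed of a pulled front in a "clock model". The dependence on velocities was included in [21, 22], with a numerical value close to $4.73$ for disks. These derivations are formal, and they agree with simulations.

**Rigorous results on Lyapunov exponents.** Hard ball systems are completely hyperbolic [17, 18]. Sinai's curvature operator [19] gives formulas and bounds for the entropy, that is, for the sum of the positive exponents. We refer to Chernov [9, 10], who also treats the small scatterer asymptotics of the periodic Lorentz gas (the case $N=2$). The sum determines $\lambda$ only within a factor of order $N$. We know of no earlier asymptotic formula for $\lambda$ with many balls.

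Lower bounds on a single exponent are delicate, because rare cancellations may destroy the growth accumulated over long times [5]. For other systems they have been obtained by adding noise [4], or by assuming that the base dynamics expands much faster than the cocycle [3]. Neither is available here. We apply Yomdin's theory [13, 24] to the pair formed by a point and a tangent vector. This idea appears, for surface diffeomorphisms, in the work of Buzzi, Crovisier and Sarig [8].

**Organization of the paper.** The results are stated in Section 1.3. Section 2 collects elementary estimates. Sections 3 and 4 relate $\lambda$ to collision chains. Section 5 compares the sequence of collisions with that of a stochastic gas, for which the speed of chains is computed in Section 6. Appendix A contains the properties of (1.2) that we need.

**Notations.** For $e\in\mathbb R^{dN}$ we write $e_{ij}=e_i-e_j$, and we set $m=dN$. The $k$-th collision has time $t_k$, pair $p_k$, incoming relative velocity $u_k$ and normal $\omega_k$. The number of collisions in $[0,T]$ is $n_T$. The diameter is always small enough, given the other parameters. Constants $C,c$ never depend on $a$. In Sections 2.1 and 6 they do not depend on $N$ either.

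### 1.1 Informal description and heuristics

A collision turns a deviation of positions into a deviation of velocities which is $1/a$ times larger. If ball $i$ carries a deviation of size $a^{-k_i}$, one expects the rule
$$k_i'=k_j'=\max(k_i,k_j)+1.\tag{1.3}$$
Balls with a very large clock $k$ are rare and meet ordinary partners. Their density $f(t,k,v)M(v)$ should therefore solve $\partial_tf(k)=Kf(k-1)-\nu f(k)$. Solutions proportional to $e^{\Lambda(\theta)t-\theta k}$ travel at speed $\Lambda(\theta)/\theta$, and $c_*$ is the least of these speeds.

The rule (1.3) ignores the fact that a collision amplifies a *difference* of two deviations. The tangent vector and the future collisions are functions of the same initial point, so they could be tuned to each other. We show that the tangent vector is piecewise close to a polynomial of bounded degree. The number of pieces created by one collision is an arbitrarily small power of $1/a$, whereas about $a^{1-d}$ periodic images of the partner may be hit. A polynomial can be tuned to only a small fraction of these images.

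### 1.2 The notion of collision chain

**Definition 1.1 (Chains).** A *word* is a finite sequence $p=(p_1,\dots,p_n)$ of pairs in $\{1,\dots,N\}$. A *chain* of length $h$ is a sequence $k_1<\dots<k_h$ with $p_{k_l}\cap p_{k_{l+1}}\neq\emptyset$. We denote by $H(p)$ the maximal length of a chain.

Let $n_0$ be the least index such that $p_1,\dots,p_{n_0}$ form a connected graph on $\{1,\dots,N\}$. We denote by $\underline H(p)$ the minimum, over $k\le n_0$, of the maximal length of a chain starting at $k$. If there is no such $n_0$, then $\underline H(p)=0$.

We write $H_T$ and $\underline H_T$ for the word of the collisions in $[0,T]$.

### 1.3 Statement of the main results

**Theorem 1.2 (Krylov's law with the exact constant).** *For every $d\ge2$,*
$$\lim_{N\to\infty}\ \limsup_{a\to0}\ \mathbb E\left|\frac{\lambda}{|\log a|}-c_*\right|=0.$$

The first ingredient justifies (1.3) for any number of balls.

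**Theorem 1.3 (Clock principle).** *Fix $N\ge2$, $T>0$ and $x\ge0$. As $a\to0$,*
$$\frac{\mathbb E\lambda}{|\log a|}\ge\frac{\mathbb E\underline H_T}{T}-o(1),\qquad \mathbb E\Big(\frac{\lambda}{|\log a|}-x\Big)_+\le\mathbb E\Big(\frac{H_T}{T}-x\Big)_++o(1).$$

The second ingredient identifies the speed.

**Theorem 1.4 (Speed of chains).** *With $T=(\log N)^2$,*
$$\liminf_{N\to\infty}\liminf_{a\to0}\frac{\mathbb E\underline H_T}{T}\ge c_*,\qquad \lim_{N\to\infty}\limsup_{a\to0}\mathbb E\Big(\frac{H_T}T-c_*\Big)_+=0.$$

Theorem 1.2 follows from these two statements and the identity $|y|=2y_+-y$.

### 1.4 Discussion

The order of the limits is that of [23], where the coefficient of $|\log a|$ is extracted at fixed $N$. In this regime Theorem 1.2 rules out a prefactor which diverges with $N$. We do not treat the thermodynamic limit at fixed density. Nor do we obtain the correction of order $(\log N)^{-2}$ predicted in [23].

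## 2 Preliminary estimates

### 2.1 Counting collisions

Call $u\in\mathbb R^d$ *$h$-resonant* if the segment $[0,h]u$ comes within $2a$ of $L\mathbb Z^d\setminus\{0\}$. Summing the solid angles $C(a/|z|)^{d-1}$ over lattice points $z$ gives
$$\big|\{\sigma\in S^{d-1}: r\sigma\text{ is $h$-resonant}\}\big|\le Chr/N.\tag{2.1}$$
The invariance of $\mathbb P$ gives the flux bound, for any function $f\ge0$ of the time and the incoming state:
$$\mathbb E\sum_{t_k\le T}f\le\frac2N\sum_{i<j}\int_0^T\!\!\int_{S^{d-1}}\mathbb E_0\big[f\,(v_{ij}\cdot\omega)_-\big]\,d\omega\,dt.\tag{2.2}$$
Under $\mathbb E_0$ we have $q_i=q_j+a\omega$, the other positions are independent and uniform, and the velocities are independent with density $M$. The same bound holds for outgoing states, with $(v_{ij}\cdot\omega)_+$.

**Lemma 2.1.** *We have $\mathbb En_T\le CNT$. For $h>0$, the mean number of collisions in $[0,T]$ with $|u_k\cdot\omega_k|\le h$ or $t_{k+1}-t_k\le h$ is at most $CN^2Th$. For every event $\mathcal B$,*
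$$\mathbb E[n_T\mathbf 1_{\mathcal B}]\le(T/h+1)\,\mathbb P(\mathcal B)+CN^2Th.\tag{2.3}$$
*In particular $n_T$ is uniformly integrable as $a\to0$.*

*Proof.* The bounds on $\mathbb En_T$ and on grazing collisions follow directly from (2.2). Consider an outgoing state under $\mathbb E_0$. A pair $e\neq\{i,j\}$ has a uniform relative position, so free motion brings it into contact within time $h$ with probability at most $Ch|v_e|/N$. The pair $\{i,j\}$ can meet again within time $h$ only if its relative velocity is $h$-resonant, and (2.1) applies. Summing over pairs gives the bound on short gaps. At most $T/h+1$ collisions are followed by a gap longer than $h$, which gives (2.3). ∎

### 2.2 The linearized flow

Free flight acts on $\xi=(\delta q,\delta v)$ by $U_t\xi=(\delta q+t\delta v,\delta v)$. Let $R$ be the orthogonal reflection of $\mathbb R^m$ given by (1.1). Differentiating (1.1), we find that a collision acts by
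$$\mathcal C\xi=\big(R\,\delta q,\ R(\delta v+a^{-1}S\,\delta q)\big),$$
where $Se$ is supported on $\{i,j\}$ and
$$(Se)_i=-(Se)_j=-(u\cdot\omega)\,\Pi^{\mathsf T}\Pi e_{ij},\qquad \Pi x=x-\frac{x\cdot\omega}{u\cdot\omega}\,u.\tag{2.4}$$
Since $u\cdot\omega<0$, the matrix $S$ is symmetric and nonnegative. It has $d-1$ eigenvalues larger than $|u\cdot\omega|$, and $\|S\|\le2|u|^2/|u\cdot\omega|$. The condition $\xi\in E_v\times E_v$ is preserved, where
$$E_v=\Big\{e\in\mathbb R^m:\ \sum_ie_i=0,\ e\cdot v=0\Big\}.$$

We write the initial position as $q(0)=q^0+v(0)$ and set $J(t)=\partial q(t)/\partial v(0)$ at fixed $q^0$. Sinai's operator $B=\dot JJ^{-1}$ starts from the identity. It becomes $(B^{-1}+g)^{-1}$ after a flight of duration $g$, and $R(B+S/a)R$ after a collision. Hence $B>0$, and $\|B\|\le1/g$ after a flight of duration $g$. If $\delta v=B\delta q$, then $|\delta q|$ is nondecreasing in time.

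Let $B_k$ be the value of $B$ just after $t_k$, with $t_0=0$, and let $g_k=\min(t_{k+1},t)-t_k$. Then
$$|\det J(t)|=\prod_{0\le t_k<t}\det(I+g_kB_k)\ \ge\prod_{0<t_k<t}\Big(\frac{g_k|u_k\cdot\omega_k|}{a}\Big)^{d-1}.\tag{2.5}$$

*Proof of the upper bound in Theorem 1.3.* A collision multiplies the larger of the two norms $|\delta q_i|+|\delta v_i|$ involved by at most $Ca^{-1}(1+\|S\|)$. By induction on the collisions,
$$\log\|D\Phi_T\|\le H_T|\log a|+T+C+\sum_{t_k\le T}\log\big(C(1+\|S_k\|)\big).$$
The mean of the last sum is bounded uniformly in $a$, by (2.2). Kingman's theorem shows that $\lambda$ exists almost surely and in $L^1$. By subadditivity, $T\lambda$ is at most the conditional expectation of $\log\|D\Phi_T\|$ given the $\Phi_T$-invariant sets. Jensen's inequality concludes the proof. ∎

## 3 Growth along a word with free parameters

In this section the word is fixed, and the times and normals are independent variables. For a given pair, set
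$$A(v,t,\omega)=a\,(u\cdot\omega)\,U_{-t}\,\mathcal C\,U_t.$$
By (2.4) this is a polynomial in $(a,v,t,\omega)$, which we use for all $\omega\in S^{d-1}$. Put $G_\emptyset(v,\xi)=|\xi|^2$ and, recursively,
$$Q_p(v,\xi,t,\omega)=G_{(p_2,\dots,p_n)}(Rv,A\xi),\qquad G_p(v,\xi)=\text{mean of $Q_p$ over }[0,T]\times S^{d-1},$$
where $R$ and $A$ refer to the pair $p_1$. These are nonnegative polynomials, quadratic in $\xi$.

Call $v$ *generic* if $v_{ij}\cdot v_{il}\ne0$ whenever $j,l\neq i$. Call a normal *grazing* if $u\cdot\omega=0$.

**Proposition 3.1.** *Let $\mathcal V$ be a compact set of generic velocities, and let $p$ be a word of length $n$ with $\underline H(p)\ge1$. Then*
$$G_p(v,\xi)\ge c\,a^{2(n-\underline H(p))}|\xi|^2\qquad\text{for } v\in\mathcal V,\ \xi\in E_v\times E_v.$$

We first show that some collision detects the vector. This is an elementary instance of the study of neutral spaces, see [18].

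**Lemma 3.2.** *Let $v$ be generic and $0\ne e\in E_v$. There are $k\le n_0$ and normals $\omega_1,\dots,\omega_{k-1}$ such that $(R_{k-1}\cdots R_1e)_{p_k}\wedge u_k\neq0$.*

*Proof.* Suppose that all these wedge products vanish identically. A grazing collision with $u\neq0$ then fixes both the current velocity and the current image of $e$. Taking all normals grazing, we get $e_{ij}=\alpha_{ij}v_{ij}$ for each pair $\{i,j\}$ among $p_1,\dots,p_{n_0}$.

Let $p_k=\{i,l\}$ and $p_{k'}=\{i,j\}$, with $k<k'\le n_0$ and $j\ne l$. Take $\omega_k=\omega$ in the dense set for which the velocities remain distinct, and take the other normals grazing. The vector $f=e-\alpha_{il}v$ is fixed by $R_k$. The condition at $k'$ therefore reads
$$f_{ij}\wedge\big(v_{ij}-(v_{il}\cdot\omega)\omega\big)=0.$$
The second factor ranges over a dense subset of a sphere. So $f_{ij}=0$, that is, $\alpha_{ij}=\alpha_{il}$. By connectedness all the $\alpha_{ij}$ equal some $\alpha$, and $e-\alpha v$ has equal components. Thus $e\perp E_v$, a contradiction. ∎

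*Proof of Proposition 3.1.*

**# Step 1: Extraction of a coefficient.** Write $\xi=(x,y)$. Choose $\sigma\in\{0,1\}$ so that $e=x+\sigma y$ satisfies $|e|\ge|\xi|/3$. Consider the position component of
$$U_{\tau_{n+1}}\mathcal C_nU_{\tau_n}\cdots\mathcal C_1U_{\sigma}\xi .$$
It is affine in each $\tau_k$. Fix $0=k_0<k_1<\dots<k_h\le n$. The coefficient of the monomial $\tau_{k_1+1}\cdots\tau_{k_h+1}$ has norm
$$a^{-h}\big|\mathcal M_h\cdots\mathcal M_2(\mathcal M_1e+aR_{k_1}\cdots R_1y)\big|,\qquad \mathcal M_l=\sum_{k_{l-1}<k\le k_l}R_{k_l}\cdots R_k\,S_k\,R_{k-1}\cdots R_{k_{l-1}+1}.$$
Let $P=\prod_{k\le n}(u_k\cdot\omega_k)\,\mathcal M_h\cdots\mathcal M_1e$. This is a polynomial in $(v,e,\omega_1,\dots,\omega_n)$ which does not involve $a$. Since all norms on polynomials of bounded degree are equivalent,
$$G_p(v,\xi)^{1/2}\ge c\,a^{n-h}\Big(\max_\omega|P|-Ca|\xi|\Big).$$
By compactness, it suffices to find, for each generic $v$ and each $0\ne e\in E_v$, indices with $h\ge\underline H(p)$ and normals such that $P\ne0$.

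**# Step 2: Choice of the indices.** Take $k_1\le n_0$ from Lemma 3.2. A nonzero polynomial on a product of spheres is nonzero on a dense open set. We may thus also require that $\omega_1,\dots,\omega_{k_1-1}$ are not grazing, and that the resulting velocity $w$ is generic. Let $k_1<\dots<k_h$ be a longest chain starting at $k_1$.

We take the normals $\omega_{k_l}$ grazing. We take the remaining normals after $k_1$ not grazing, but so close to grazing that the velocity stays in a small neighbourhood of $w$. This neighbourhood is chosen so that $\tilde v_{ij}\cdot\hat v_{il}\ne0$ for any two of its points $\tilde v,\hat v$ and all $j,l\ne i$.

With these choices only the term $k=k_l$ of $\mathcal M_l$ contributes to $P$. By (2.4), at a grazing normal $(u\cdot\omega)RS$ is a nonzero multiple of the map $S'$ given by
$$(S'f)_i=-(S'f)_j=(f_{ij}\cdot\omega)\omega.$$
If $f_{ij}\wedge u\ne0$, there is a grazing $\omega$ with $S'f\ne0$. This is the case at $k_1$.

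**# Step 3: Propagation along the chain.** Suppose that the vector obtained at $k_l$ is supported on $p_{k_l}=\{i,j\}$, with components $\pm\beta\omega_{k_l}\ne0$. Let $p_{k_{l+1}}=\{i,j'\}$. The intermediate reflections change only the components of balls involved in a collision that can be reached by a chain from $k_l$. Neither $i$ nor $j'$ is such a ball, since our chain is a longest one.

Hence at $k_{l+1}$ the difference $f_{ij'}$ equals $\beta\omega_{k_l}$ or $2\beta\omega_{k_l}$. This vector is orthogonal to $u_{k_l}$, while $u_{k_{l+1}}$ is not. So $f_{ij'}\wedge u_{k_{l+1}}\neq0$, and we can continue. We end with $P\neq0$. ∎

## 4 The clock principle

We now prove the lower bound in Theorem 1.3. The task is to show that actual times and normals do almost as well as free ones.

Fix an integer $n_1$ and $\eta\in(0,1)$. Let $e(v)\in E_v$ be a smooth unit vector field on an open set of generic velocities of full measure, and let $\mathcal V$ be a compact subset of this set. We follow the tangent vector $\xi(0)=(e(v),e(v))$ along trajectories with $v(0)\in\mathcal V$. It satisfies $\delta v=B\delta q$, and the energy is bounded.

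Cut time into windows $[lT,(l+1)T)$. Inside a window, we transport the current state $(q,v)$ and the current vector $\xi$ back to time $lT$ by free flight, and call the result the *reference data*. They evolve by two kinds of stages.

- A collision at time $lT+\tau$ replaces $(q,v)$ by $(q+\tau(v-Rv),Rv)$, and $\xi$ by a multiple of $A(v,\tau,\omega)\xi$.
- The end of a window applies $U_T$ to both.

Call a collision *exceptional* if the reference data before it satisfy, for some nonempty word $p$ of length at most $n_1$,
$$G_p(v,\xi)\ge a^{3n_1+1}|\xi|^2\qquad\text{and}\qquad Q_p(v,\xi,\tau,\omega)<a^\eta G_p(v,\xi).\tag{4.1}$$

**Proposition 4.1 (Cancellations are rare).** *Let $\mathsf e_D$ be the number of exceptional collisions in the first $D$ windows, with $\mathsf e_D=0$ if $v(0)\notin\mathcal V$. Then*
$$\lim_{a\to0}\ \sup_{D\ge1}\ D^{-1}\mathbb E\,\mathsf e_D=0.$$

### 4.1 Smooth parametrizations

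Let $\mathbb I=(0,1)^m$. We use the following known facts. In (a) and (c), the constants depend on the family but not on its member.

**(a) The algebraic lemma** [2, 13]. Fix $r$ and a semialgebraic family of sets $E\subset\mathbb I$. Up to a null set, each $E$ is covered by the images of at most $C$ injective maps $\phi:\mathbb I\to E$ with $\|\phi\|_{C^r}\le C$.

**(b) Yomdin's lemma** [13, 24]. Let $f:\mathbb I\to\mathbb R^{m'}$ satisfy $\|f\|_{C^r}\le F$, with $F\ge1$. Then $\{|f|\le1\}$ is covered by the images of at most $CF^{m/r}$ maps $\phi:\mathbb I\to\mathbb I$ with $\|\phi\|_{C^r}+\|f\circ\phi\|_{C^r}\le C$. Here $C=C(m,m',r)$.

**(c) Volumes.** The volume of the members of a bounded semialgebraic family is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [11, 12]. Hence it has at most $C$ intervals of monotonicity on each line of parameters.

**(d) Remez's inequality** [7]. If $Q\ge0$ is a polynomial of bounded degree on $[0,T]\times S^{d-1}$ with mean $G$, then $|\{Q<\epsilon G\}|\le C\epsilon^{c}$.

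Fix $q^0$. A *chart* is a triple of $C^r$ maps $(\Theta,Z,X)$ from $\mathbb I$ to $\mathbb R^m$, $\mathbb R^{2m}$, $\mathbb R^{2m}$, such that the derivatives of $Z$ and $X$ of orders $1,\dots,r$ are bounded by one. Its *weight* is $w=\sup|\det D\Theta|$. The chart *represents* a trajectory at a given stage if there is $y\in\mathbb I$ such that:

- $\Theta(y)$ is the initial velocity of the trajectory;
- for $y'$ near $y$, $Z(y')$ is a lift of the reference state of the trajectory issued from $\Theta(y')$;
- $X(y)$ is a multiple of the reference vector, and $\frac12\le|X(y)|\le1$.

We discard charts which represent no trajectory. On the others, the velocity and $X$ are bounded.

**Lemma 4.2 (One collision).** *Let $s=1/(2d)$. There is $\kappa>0$ such that, for each $\delta>0$, there are $r$ and $C$ with the following property. Take a chart of weight $w$, a pair $\{i,j\}$, an integer $\ell\ge1$ and $\iota\in\{0,1\}$. Consider the represented trajectories whose next stage is a collision of $\{i,j\}$ with $|u\cdot\omega|\ge2^{-\ell}$, which is exceptional if $\iota=1$. After this collision, almost all of them are represented by a finite family of charts whose weights satisfy*
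$$\sum(w')^s\le2^{C\ell}\,a^{\iota\kappa-\delta-(d-1)(1-s)}\,w^s.$$

*Proof.* Let $\alpha=3n_1+2d+3$, $r>\alpha$ and $\gamma=\alpha/r$.

**# Step 1: Polynomial approximation.** Cover $\mathbb I$ by $Ca^{-m\gamma}$ subcubes of side $a^\gamma$, and rescale one of them to $\mathbb I$. Then $Z$ and $X$ are within $Ca^\alpha$ of polynomials $(\tilde q,\tilde v)$ and $\tilde X$ of degree less than $r$.

If $\iota=0$, let $\Sigma=\mathbb I\times[0,T]\times S^{d-1}$. If $\iota=1$, let $\Sigma$ be the subset where
$$Q_p(\tilde v,\tilde X,\tau,\omega)<2a^\eta G_p(\tilde v,\tilde X)$$
for some word $p$ of length at most $n_1$. By (4.1) and the choice of $\alpha$, the trajectories under consideration have $(y,\tau,\omega)\in\Sigma$. By (d), $|\Sigma|\le Ca^{\iota c\eta}$, with $c$ independent of $r$.

For $z\in\mathbb R^d$, define
$$E_z=\big\{y:\ |\tilde q_{ij}(y)+\tau\tilde v_{ij}(y)-a\omega-z|_\infty\le a^{\alpha-1}\text{ for some }(\tau,\omega)\text{ with }(y,\tau,\omega)\in\Sigma\big\}.$$
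Each trajectory under consideration has $y\in E_z$ for some $z\in L\mathbb Z^d$. The set $E_z$ is empty for $z$ outside a ball of radius $C$.

**# Step 2: Summation over the periodic images.** For fixed $y$, the map $(\tau,\omega)\mapsto\tilde q_{ij}+\tau\tilde v_{ij}-a\omega$ has Jacobian at most $Ca^{d-1}$. The image of the section $\Sigma_y$ is a bounded member of a fixed semialgebraic family. Such sets meet lines in boundedly many intervals. Thickening the image by $a^{\alpha-1}$, one coordinate at a time, thus adds at most $Ca^{\alpha-1}$ to its volume. By Fubini's theorem,
$$\int|E_z|\,dz\le Ca^{d-1}\big(|\Sigma|+a^{d-1}\big).$$
By (c), the function $z\mapsto|E_z|^s$ has bounded variation on every line. We replace sums by integrals, one coordinate at a time, and use Hölder's inequality. Since $L=Ca^{2s(d-1)}$,
$$\sum_{z\in L\mathbb Z^d}|E_z|^s\le L^{-d}\Big(\int|E_z|^sdz+CL\Big)\le Ca^{\iota\kappa-(d-1)(1-s)},\qquad\kappa=s\min(c\eta,d-1).\tag{4.2}$$

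Parametrize each $E_z$ by (a). Injectivity gives $\int|\det D\phi|\le|E_z|$. On a cube of side $a^\gamma$, the function $\det D\phi$ is within $Ca^{\gamma(r-1)}$ of a polynomial of bounded degree, whose supremum is controlled by its mean modulus. Therefore
$$\sup|\det D\phi|\le C\big(a^{-m\gamma}|E_z|+a^{\alpha-1}\big).\tag{4.3}$$

**# Step 3: Restoring the bounds on derivatives.** Compose the chart with one map $\phi$. Let $b$ be the projection of $q_{ij}-z$ on $u^\perp$. On the trajectories under consideration,
$$\omega=\frac ba-\sqrt{1-|b/a|^2}\,\frac u{|u|},\qquad\tau=\frac{(z+a\omega-q_{ij})\cdot u}{|u|^2},$$
with $|u|\ge2^{-\ell}$ and $1-|b/a|^2\ge c4^{-\ell}$. We extend these formulas to $\mathbb I$ by smooth cutoffs equal to one near the corresponding points.

Then $\|b/a\|_{C^r}\le2^{C\ell}/a$, and we apply (b) to $b/a$. After this, $\omega$, $\tau$, $AX$ and the new reference state have derivatives bounded by $2^{C\ell}$.

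On our trajectories we have $2^{-C\ell}a^2\le|AX|\le C$. For each of the $C(\ell+|\log a|)$ possible dyadic ranges $[2^{j-1},2^j]$ of $|AX|$, we apply (b) to $2^{-j}AX$. A last subdivision into $2^{C\ell}$ cubes produces charts.

This step uses at most $2^{C\ell}a^{-3m/r}|\log a|$ maps, each with Jacobian at most $C$. Together with (4.2) and (4.3), we obtain
$$\sum(w')^s\le2^{C\ell}|\log a|\,a^{-2m\gamma-3m/r}\,a^{\iota\kappa-(d-1)(1-s)}w^s.$$
It remains to take $r$ large. ∎

*Proof of Proposition 4.1.* Let $\ell_k\ge1$ be the least integer such that $|u_k\cdot\omega_k|\ge2^{-\ell_k}$ and $g_k\ge2^{-\ell_k}$, where $g_k$ is as in (2.5) with $t=DT$. Put $n=n_{DT}$ and $\mathsf L=D+\sum_{k\le n}\ell_k$. Lemma 2.1 gives $\mathbb E\mathsf L\le CD$.

The *type* of a trajectory is the list of its stages up to time $DT$. For each collision it records the pair, the integer $\ell_k$, and whether the collision is exceptional. Fix $q^0$ and a type. Initially $C$ charts suffice. At the end of a window, each chart is replaced by $C$ charts of no larger weight. By Lemma 4.2, almost all trajectories of this type are represented at time $DT$ by charts with
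$$\sum w^s\le2^{C\mathsf L}a^{\kappa\mathsf e_D-\delta n-(d-1)(1-s)n}.$$
At a point representing such a trajectory we have $|\det D\Theta|\,|\det J(DT)|\le C$, because $Z$ has bounded derivatives. By (2.5), it follows that $|\det D\Theta|\le w_0:=2^{C\mathsf L}a^{(d-1)n}$ there.

Each chart thus accounts for a set of initial velocities of measure at most $\min(w,w_0)\le w^sw_0^{1-s}$. Integrating in $q^0$, we find
$$\mathbb P(v(0)\in\mathcal V,\ \text{given type})\le2^{C\mathsf L}a^{\kappa\mathsf e_D-\delta n}.$$
The sum of $2^{-C'\mathsf L}$ over all types is at most one if $C'$ is large. Hence
$$\mathbb E\Big[\mathbf 1_{v(0)\in\mathcal V}\exp\big((\kappa\mathsf e_D-\delta n)|\log a|-C\mathsf L\big)\Big]\le1.$$
Using $x\le e^x$, we get $\kappa\,\mathbb E\mathsf e_D\le D\big(\delta\,\mathbb En_T+C/|\log a|\big)$. Let $a\to0$ and then $\delta\to0$. ∎

### 4.2 The lower bound in Theorem 1.3

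Let $\varepsilon\in(0,1)$. By Lemma 2.1, we can choose $n_1$ with $\mathbb E[n_T\mathbf 1_{n_T>n_1}]\le\varepsilon$. Call a window *good* if it contains at most $n_1$ collisions, starts with $v\in\mathcal V$, and has no collision during its last $h$ units of time. Choose $\mathcal V$ and $h$ so that each of the last two conditions fails with probability at most $\varepsilon/n_1$. Take $\eta=\varepsilon/n_1$.

Consider a good window without exceptional collisions. Let $p$ be its word, of length $n$, and suppose $\underline H(p)\ge1$. Let $\xi^0$ be the vector at the start of the window, let $\xi^k=A_k\xi^{k-1}$, and let $v^k$ be the velocity after $k$ collisions. We claim that
$$G_{(p_{k+1},\dots,p_n)}(v^k,\xi^k)\ge a^{k\eta}G_p(v^0,\xi^0).$$
Indeed, suppose that this holds for some $k<n$. Proposition 3.1 and $|\xi^k|\le C|\xi^0|$ give the first inequality in (4.1) for the remaining word. So the second one fails, which is the claim for $k+1$.

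The true reference vector at the end is $\xi^n/\prod_k(a\,u_k\cdot\omega_k)$. Its norm is therefore at least $ca^{\varepsilon-\underline H(p)}|\xi^0|$. At the end of the window we also have $|\delta v|\le|\delta q|/h$. Hence $\log|\delta q|$ increases by at least $(\underline H(p)-\varepsilon)|\log a|-C$ over the window. Over any other window it does not decrease.

On the event $v(0)\notin\mathcal V$ we use $\|D\Phi_t\|\ge1$. Stationarity gives
$$\frac{\mathbb E\log\|D\Phi_{DT}\|}{D|\log a|}\ge\mathbb E\underline H_T-5\varepsilon-\frac{n_1\mathbb E\mathsf e_D}{D}-\frac C{|\log a|}.$$
We let $D\to\infty$ and apply Proposition 4.1. This proves Theorem 1.3. ∎

## 5 Comparison with a resampled gas when $a\to0$

At fixed $N$ a ball winds many times around the torus between collisions. As in the periodic Lorentz gas [16], the lattice leaves some memory in the limit. We keep this memory for each pair, and remove only the dependence between pairs.

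A *state* consists of velocities $v$ and of a *phase* $x_e\in\mathbb T$ for each pair $e$. Phases move by $\dot x_e=v_e$, and (1.1) is applied when $x_e=a\omega$. For hard balls, $x_{ij}=q_i-q_j$.

In the *resampled gas*, the initial phases are independent and uniform outside the ball $B(0,a)$. At each collision of $\{i,j\}$, the phases of the pairs containing exactly one of $i,j$ are drawn again from this law. This is a variant of the random shift model of Mari and Kurchan [15].

Free motion, reflection and redrawing all preserve the flux of the initial product measure through the collision surfaces. The resampled gas is therefore stationary. It satisfies (2.2), with independent uniform phases, and Lemma 2.1.

**Proposition 5.1.** *Fix $N$ and $T$. The total variation distance between the laws of the word in $[0,T]$ for the two gases tends to zero with $a$.*

Given a state $\Xi=(t,v,x)$ at time $t$, the *alarm* of $e$ is the pair $(t',\omega)$ describing the first entry of the free motion $x_e+(t'-t)v_e$ into $B(0,a)$, with $t<t'\le T$. If there is none, the alarm is a symbol $\dagger$.

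Fix nested finite partitions of $[0,T]\times S^{d-1}$, indexed by dyadic $h$, into cells of diameter at most $h$ with piecewise smooth boundaries. We count $\dagger$ as one more cell. Let $[\Xi]_h$ be the list of the cells of all alarms, together with the cell of $v$ in the grid of mesh $ha$.

We shall use the following count. If the phase is uniform and $|v_e|\le C$, then
$$\text{the mean number of lattice points passed at a time in $I$, with impact parameter in $aO$, is at most }C|I||O|.\tag{5.1}$$

The next lemma prepares a second moment argument with two trajectories, in the spirit of [6].

**Lemma 5.2.** *Let $z$ be a random point with a continuous density on a manifold. Let $u_1(z),u_2(z)$ be smooth vectors, independent of $a$. Assume that, almost everywhere, $u_1\wedge u_2\ne0$ and the maps $z\mapsto u_l/|u_l|$ are submersions. Let $g_l(z,x)$ be the indicator that the alarm of phase $x+y_l$ and velocity $u_l(z)$ lies in a given cell, minus its mean in $x$. Let $g=g_1$ or $g=g_1g_2$. If $z'$ is an independent copy of $z$, then*
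$$\mathbb E\Big|L^{-d}\int_{\mathbb T}g(z,x)g(z',x)\,dx\Big|\to0,$$
*uniformly in the shifts $y_l$. For $g=g_1$, only the submersion assumption on $u_1$ is needed.*

*Proof.* We may restrict $z$ to a compact set on which the assumptions hold uniformly. By (5.1), a translation by $(\tau u_l+ay)/\mathsf R$, with $\tau,y$ bounded and $\mathsf R$ large, changes $g_l$ little in mean. Average such translations against fixed probability densities in $\tau$ and $y$ whose Fourier transforms are supported in the unit ball. Up to an error which vanishes as $\mathsf R\to\infty$, we may thus assume that $|g_l|\le1$ and that $g_l$ has its spectrum in
$$\mathcal K_l(z)=\big\{k\in(2\pi/L)\mathbb Z^d\setminus\{0\}:\ |k|\le\mathsf R/a,\ |k\cdot u_l(z)|\le\mathsf R\big\}.$$
We have $\mathbb P(k\in\mathcal K_l)\le C/|k|\le CL$. Summing over $k$,
$$\mathbb E\,\#\{k\in\mathcal K_l:|k|\le\sigma/a\}\le C\sigma^{d-1}.\tag{5.2}$$
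So the cardinality of the spectrum of $g(z',\cdot)$ is tight. It suffices to show that any given frequency $k$ lies in the spectrum of $g(z,\cdot)$ with probability $o(1)$, uniformly in $k$. For $g=g_1$ we have just seen this.

For $g=g_1g_2$, cut the domain of $z$ into cubes of side $\rho$. Suppose that $k_1\in\mathcal K_1(z)$ and $k-k_1\in\mathcal K_2(z)$ for some $z$ in a given cube. Then $ak_1$ lies in two transverse slabs of width $C\rho$, which leaves at most $C\rho^2/a$ values of $k_1$. If $|k_1|\ge\rho^{1/2}/a$, each value belongs to $\mathcal K_1(z)$ on a fraction at most $Ca\rho^{-3/2}$ of the cube. Smaller $k_1$ are handled by (5.2). The total probability is at most $C\rho^{1/2}$, and $\rho$ is arbitrary. ∎

*Proof of Proposition 5.1.* Let $\Xi_n$ be the state just after the $n$-th collision, and $\Xi_0$ the initial state. For a word $p$ of length $n$, let $\mu_{p,h}$ be the law of $[\Xi_n]_h$, restricted to the event that $t_n\le T$ and that the first $n$ pairs form $p$. We show by induction on $n$ that, for every $h$, the measures $\mu_{p,h}$ of the two gases differ by $o(1)$ in total variation. This suffices, because $n_T$ is tight and the word ends exactly when all alarms are $\dagger$.

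**# Step 0: The initial state.** A test function of $[\Xi_0]_h$ bounded by one is a sum of boundedly many terms $\Psi(v)\prod_e\mathbf 1_e$. Here $|\Psi|\le1$, and $\mathbf 1_e$ is the indicator of a cell for the alarm of $e$. Write each $\mathbf 1_e$ as its mean over the phase plus a centred part. The product of the means gives the resampled gas, up to $O(a)$.

Any other term has a centred factor, for a pair $\{i,j\}$ say. Integrate first in $v_i$, and bound by one the factors which do not involve $i$. Then apply the Cauchy–Schwarz inequality in the remaining variables. This doubles $v_i$, and the integral over the positions $q_l$, $l\ne i$, factorizes. The factor $l=j$ tends to zero by Lemma 5.2, with $z=v_i$. The estimate is uniform in $\Psi$.

**# Step 1: Regular trajectories.** Let $n\ge1$, $p_n=\{1,2\}$ and $\varepsilon>0$. There are $\beta,\rho>0$ such that, in both gases, the following holds on $[0,T]$ with probability at least $1-\varepsilon$.

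1. We have $|v|\le1/\beta$ and $|v_e|\ge\beta$ for all $e$. Collisions satisfy $|u\cdot\omega|\ge\beta$, and are $\beta$-separated from each other and from $0$ and $T$. At time $0$ and at each collision, the other pairs have $|x_e|\ge2a$.
2. In each state $\Xi_k$, the alarm times are $\rho$-separated. No free motion of a phase passes a lattice point, during $[-1,T+1]$, with an impact parameter whose norm is within $\rho a$ of $a$.
3. Each $[\Xi_k]_h$ is unchanged when $v$ and $x$ move by at most $\rho a$, and $t_k$ by at most $\rho$.

The first property follows from (2.2) and Lemma 2.1. When it holds, each flight contains a multiple of $\beta/2$. At such a time the phases are uniform, pairwise independent and independent of $v$, up to $O(a)$ in total variation. The other two properties then follow from (5.1), for small $\rho$. We call these trajectories *regular*.

**# Step 2: Rotating the last normal.** In the resampled gas, write $x_{ij}=q_i-q_j+s_{ij}$, with a new shift $s_{ij}$ at each drawing. For hard balls the shifts are zero. Fix all shifts and $q^0$. Section 2.2 then applies to both gases. The variables $t_n,\omega_n,q_2(t_n),\dots,q_N(t_n)$ are local coordinates for $v(0)$, in which Lebesgue measure has density
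$$a^{d-1}|u_n\cdot\omega_n|\,/\,|\det J(t_n)|.\tag{5.3}$$
Let $\Omega$ be antisymmetric, with $\|\Omega\|\le\zeta$. Consider the flow $\omega_n\mapsto e^{\sigma\Omega}\omega_n$, $0\le\sigma\le1$, with the other coordinates fixed, and start it from a regular trajectory.

The corresponding variation satisfies $\delta v=B\delta q$ and $|\delta q(t_n)|\le\zeta a$. The norm $|\delta q|$ is nondecreasing, and $\delta q$ is affine on flights of length at least $\beta/2$. So $|\delta q|+|\delta v|\le C\zeta a$ before $t_n$. The earlier collision times vary at rate $C\zeta a$. So do the earlier normals, which are the directions of the velocity jumps. If $\zeta$ is small compared with $\beta$ and $\rho$, no collision appears or disappears before $t_n$, and the flow exists up to $\sigma=1$.

Next, recall that $B_k=R_k\big((B_{k-1}^{-1}+g_{k-1})^{-1}+S_k/a\big)R_k$. The map $B\mapsto(B^{-1}+g)^{-1}$ is $1$-Lipschitz on positive matrices, and its derivative in $g$ is bounded by $g^{-2}$. By induction, $B_k$ varies at rate $C\zeta$ for $k<n$. By the product formula in (2.5), the density (5.3) changes by a factor $1+O(\zeta)$.

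The time-one map is thus injective on regular trajectories with word $p$, preserves this word, and distorts probabilities by a factor $1+O(\zeta)$. Let $\Xi_n^\omega$ be the state obtained from the original trajectory by using the normal $\omega=e^\Omega\omega_n$ in the $n$-th collision and setting $x_{12}=a\omega$, with no other change. It is within $C\zeta a$ of the state $\Xi_n$ of the image trajectory. By property 3, for small $\zeta$, replacing $\Xi_n$ by $\Xi_n^\omega$ changes $\mu_{p,h}$ by at most $10\varepsilon$.

We take $\Omega$ random with a smooth density. Then $\omega$ has a smooth density $\varrho(\omega_n,\cdot)$, independent of $a$.

**# Step 3: Redrawing the phases.** For hard balls, we claim that redrawing $x_{1j}$ and $x_{2j}$, $j\ge3$, changes the law of $[\Xi_n^\omega]_h$ by $o(1)$. Expand a test function as in Step 0, centring only the indicators of these pairs. Bound by one the factors describing the past and the alarms of the pairs disjoint from $\{1,2\}$. Each error term is then at most the mean of
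$$\Big|\int\varrho(\omega_n,\omega)\,\Psi(t_n,v,\omega)\prod_{j\ge3}g^{(j)}(\omega,q_j)\,d\omega\Big|.$$
Here $v$ is the incoming velocity and $|\Psi|\le1$. Each $g^{(j)}$ is a product of zero, one or two centred factors, and at least one of these products is nonempty.

Sum over all collisions and apply (2.2). Under $\mathbb E_0$ the $q_j$ are independent, so the Cauchy–Schwarz inequality factorizes the integral again. We use Lemma 5.2 with $z=\omega$ and $u_l=v_l'(\omega)-v_j$. Its assumptions hold for almost every $v$, since $v_1'$ and $v_2'$ are antipodal points which range over a sphere. Dominated convergence proves the claim.

**# Step 4: Conclusion.** Up to $10\varepsilon+o(1)$, the measure $\mu_{p,h}$ is now obtained from $\Xi_{n-1}$ by the same rule in both gases. One reads $p_n,t_n,\omega_n$ from the earliest alarm, draws $\omega$ with density $\varrho(\omega_n,\cdot)$, reflects the velocities and draws the new phases. The alarms of the pairs disjoint from $p_n$ are kept.

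Let $h'$ be much smaller than $h$, $\rho$ and $\zeta$. In this rule, replace the velocity and the alarms of $\Xi_{n-1}$ by fixed points of their $h'$-cells. The law of $\omega$ changes by $O(h')$ in total variation. For given $\omega$, the outgoing velocity moves by $O(h'a)$ and the time by at most $h'$. Outside an event of probability $O(\varepsilon)$, the outcome is unchanged. This follows from properties 2 and 3 and, for the new phases, from (5.1).

So $\mu_{p,h}$ is within $O(\varepsilon)+o(1)$ of the image of $\mu_{(p_1,\dots,p_{n-1}),h'}$ by a sub-Markov kernel common to both gases. The constant in $O(\varepsilon)$ is absolute. This closes the induction. ∎

## 6 The speed of collision chains

We prove Theorem 1.4. Let $T=(\log N)^2$. We work with the resampled gas until the last step. The symbol $o(1)$ now refers to $N\to\infty$, uniformly for $a$ small enough depending on $N$. "Resonant" means $T$-resonant.

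### 6.1 Collision rates

Call a pair *tied* if the last collision of each of its balls was with the other one. Given the past of the velocities, the phases of the untied pairs are independent. Each is a uniform point, moved freely since it was drawn, and conditioned not to have entered the ball.

For a freshly drawn phase, the first entry $(\tau,\omega)$ has density at most $(1+O(a))N^{-1}(u\cdot\omega)_-$. Equality holds on $[0,T]$ if $u$ is not resonant, since the collision cylinder then does not overlap itself. The conditioning event has probability $1-O(T|u|/N)$.

Let $V=(\log N)^{2/3}$. While all speeds are at most $V$, an untied pair therefore collides at a rate $r_{ij}(d\omega)$ such that
$$\mathbf 1_{\{v_{ij}\text{ not resonant}\}}\frac{(v_{ij}\cdot\omega)_-}N\,d\omega\ \le\ r_{ij}(d\omega)\ \le\ (1+N^{-1/2})\frac{(v_{ij}\cdot\omega)_-}N\,d\omega.\tag{6.1}$$
We put $r_{ij}=0$ for tied pairs.

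Let $\varsigma$ be the first time at which one of the following conditions fails.

- All speeds are at most $V$, and each ball has at most $\sqrt N$ resonant partners.
- For each $i$, and each $\Gamma$ in a fixed finite list of functions of polynomial growth, $|N^{-1}\sum_j\Gamma(v_i,v_j)-\int\Gamma(v_i,\cdot)M|\le N^{-1/3}$.
- The empirical measure of the velocities is within $N^{-c}$ of $M$ in the bounded Lipschitz distance, for a small $c>0$.

For independent Gaussian velocities, these conditions fail with a probability smaller than any power of $1/N$. This follows from (2.1) and the inequalities of Hoeffding and McDiarmid. By (2.2), $\mathbb P(\varsigma\le T)\le N^{-10}$.

Before $\varsigma$, for all $i$ and for the finitely many functions $F$ used below,
$$\sum_j\int F(v_i,v_j,\omega)\,r_{ij}(d\omega)=\iint F(v_i,v_*,\omega)(u\cdot\omega)_-M(v_*)\,d\omega\,dv_*+O(N^{-1/4}).\tag{6.2}$$

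Call a collision *red* if its outgoing relative velocity $u'$ is resonant, and *doubly red* if $u$ is resonant too. A tied pair can collide again before $T$ only after a red collision. Under the normalized measure $(u\cdot\omega)_-d\omega$, the direction of $u'$ has density $C(|u'-u|/|u|)^{3-d}$, which belongs to some $L^q$ with $q>1$. By (2.1), the proportion of red collisions for given $u$ is at most $C(T|u|/N)^c$.

This has two consequences. Before $\varsigma$, each ball has red collisions with untied partners at rate at most $N^{-c}$, after decreasing $c$. Moreover, by (2.1) and (2.2),
$$\mathbb E\,\#\{\text{doubly red collisions in }[0,T]\}\le CNT(T/N)^{1+c}=o(1).\tag{6.3}$$

### 6.2 The upper bound

Fix $0<\theta'<\theta$. Lemma A.1 provides a function $\varphi\ge1$ of polynomial growth with $e^{\theta'}K\varphi\le(\Lambda(\theta)+\nu)\varphi$.

Run the clocks (1.3) from zero, but omit the increment $+1$ at doubly red collisions. Let $H'=\max_ik_i(T)$. By (6.3), $\mathbb E(H_T-H')=o(1)$.

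Let $b=e^{\theta'}\sup_{|v|\le2V}\varphi$, which is at most a power of $\log N$. Put $\varphi_i=b$ if the last collision of $i$ was red, and $\varphi_i=\varphi(v_i)$ otherwise. Define
$$W=\sum_ie^{\theta'k_i}\varphi_i.$$

A collision of a tied pair does not increase $W$ before $\varsigma$. Indeed, both balls have the same clock and weight $b$. If the collision is red, it is doubly red and nothing changes. Otherwise $b$ is replaced by $e^{\theta'}\varphi\le b$.

For the other collisions we use $e^{\theta'\max(k_i,k_j)}\le e^{\theta'k_i}+e^{\theta'k_j}$ and (6.2). The drift of $W$ before $\varsigma$ is at most
$$\sum_ie^{\theta'k_i}\big(e^{\theta'}K\varphi(v_i)-\nu(v_i)\varphi_i+o(1)\big)\le(\Lambda(\theta)+o(1))\,W.$$
Hence $\mathbb E[e^{\theta'H'}\mathbf 1_{\varsigma>T}]\le Nb\,e^{(\Lambda(\theta)+o(1))T}$, where $\log(Nb)=o(T)$. On the event $\varsigma\le T$ we use $H_T\le n_T$ and (2.3) with $h=N^{-3}$. We obtain
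$$\mathbb E\big(H_T/T-\Lambda(\theta)/\theta'\big)_+=o(1).$$
By Proposition 5.1 and uniform integrability, this holds for hard balls as well. Optimizing over $\theta'$ and $\theta$ gives the second assertion of Theorem 1.4.

### 6.3 The lower bound

The *cone* of a ball, from a given time, is the set which initially contains this ball and absorbs every collision partner of its members.

**# Step 1: The cone fills the gas.** Include $\Gamma=\mathbf 1_{|v-v_*|\le c}$ in the list, with $c$ small. Before $\varsigma$, any set of at least $N/2$ balls contains, for each $i$, at least $N/4$ untied nonresonant partners $j$ with $|v_{ij}|>c$. By (6.1), a cone of size $k$ grows at rate at least $c\min(k,N-k)$. The mean time until it fills the gas, or until $\varsigma$, is thus at most $C\log N$. With probability $1-o(1)$, the cone of ball $1$ contains all balls at time $T_2=(\log N)^{3/2}$.

**# Step 2: Construction of a long chain.** Fix $0<c_0<c_*$. Take a large $\mathsf R$, then $T_1$ and $\pi$ from Lemma A.2, and finally a large integer $\mathsf J$. Starting from ball $1$ at time zero, we perform cycles of the following form.

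- Follow the current ball for one unit of time. If its speed then exceeds $\mathsf R/2$, the cycle ends and we keep this ball.
- Otherwise, regard the two balls leaving each collision in its cone as the children of the incoming member, and form the levels of Lemma A.2. Stop at the first empty level, or at level $\mathsf J$. The next cycle starts from a ball of the last nonempty level.

A cycle is *complete* if level $\mathsf J$ is nonempty. A cycle of duration $\tau$ extends the chain by at least $c_0(\tau-1-T_1)$.

Let $\varsigma'$ be the minimum of $\varsigma$ and of the first time at which the cone of the current cycle has a red collision, a collision between two members, or more than $N^{1/4}$ members. Until then, this cone is dominated by a Yule process of rate $CV$ run for a bounded time, whose second moment is $N^{o(1)}$. There are at most $T+1$ cycles. The bounds of Section 6.1 give $\mathbb P(\varsigma'\le T)=o(1)$.

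**# Step 3: Cycles are often complete.** We have $|v'|^2-|v|^2=(v_*\cdot\omega)^2-(v\cdot\omega)^2$. By (6.2), the drift of $|v|^2$ for the followed ball is at most $C-c|v|^3$. So the conditional mean $y$ of $|v|^2\mathbf 1_{t<\varsigma'}$ satisfies $\dot y\le C-cy^{3/2}$. After one unit of time we have $y\le C$, whatever the initial speed. If $\mathsf R$ is large, the first part of the cycle succeeds, or is interrupted by $\varsigma'$, with conditional probability at least $1/2$.

In the second part, each member with bounded velocity meets new partners at rate $(u\cdot\omega)_-\mu_N(dv_*)\,d\omega$, up to a measure of mass $o(1)$. Here $\mu_N$ is the empirical measure. It converges weakly to $M$, with bounded second moments if we include $|v_*|^2$ in the list. Continue the process after $\varsigma'$ as the Boltzmann tree of Appendix A, and remove the members that leave $(-\mathsf R,\mathsf R)^d$. The jump rates per member are bounded and the jump kernels converge weakly. So the process converges in law on $[0,\mathsf JT_1]$ to the tree with the same removal, uniformly in the past and in the initial velocity $|v|\le\mathsf R/2$. Nonemptiness of level $\mathsf J$ is almost surely an open condition.

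Thus each cycle is complete or interrupted with conditional probability at least $\pi/4$. The mean number of cycles started before $\min(T,\varsigma')$ is therefore at most $(4/\pi)(T/(\mathsf JT_1)+2)$.

Let $\mathcal H$ be the maximal length of a chain in $[0,T-2T_2]$ which starts with a collision of ball $1$. We have shown that
$$\mathbb E\min(\mathcal H/T,c_0)\ge c_0\Big(1-\frac{4(1+T_1)}{\pi\mathsf JT_1}\Big)-o(1).\tag{6.4}$$

**# Step 4: Return to hard balls.** By Proposition 5.1, Step 1 and (6.4) hold for hard balls. Their flow is stationary and reversible. With probability $1-o(1)$, the collisions in $[0,T_2]$ form a connected graph, and every other ball is linked to ball $1$ by a chain in $[T_2,2T_2]$.

On this event, every collision $k\le n_0$ can be joined to any chain starting from ball $1$ in $[2T_2,T]$. Hence $\mathbb E\underline H_T/T$ is at least the right-hand side of (6.4), up to $o(1)$. We let $N\to\infty$, then $\mathsf J\to\infty$ and $c_0\to c_*$. This proves Theorem 1.4, and with it Theorem 1.2. ∎

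## A The tilted Boltzmann operator

Write $v'=v+x$ and $v_*'=v+y$, with $x\perp y$. This change of variables shows that $K$ has the kernel
$$\mathsf k(v,v+x)=\int_{x^\perp}\big(|x|^{2-d}+|x|^{-1}|y|^{3-d}\big)M(v+x+y)\,dy.$$
It is positive and continuous off the diagonal, and $M(v)\mathsf k(v,v')$ is symmetric. For $v$ in a bounded set it is dominated by the integrable function
$$\bar{\mathsf k}(x)=C\big(|x|^{2-d}+|x|^{-1}\big)e^{-|x|^2/4}.$$
Since $K1=2\nu$, the quadratic form of $K$ is continuous on $L^2(\nu M)$.

**Lemma A.1 (Super-solution).** *Let $0<\theta'<\theta$. Then $\Lambda(\theta)<\infty$, and there is a measurable $\varphi\ge1$ of polynomial growth such that $e^{\theta'}K\varphi\le(\Lambda(\theta)+\nu)\varphi$ everywhere.*

*Proof.* Let $\psi=(1+|v|)^q$. As $|v|\to\infty$, the ratio $K\psi/(\nu\psi)$ tends to the mean of $\cos^q\chi+\sin^q\chi$ over the collision angle $\chi$. This mean tends to zero as $q\to\infty$. We fix $q$ so that $e^\theta K\psi\le\nu\psi/4$ outside a ball $\mathcal B$. Schur's test, $\langle f,Kf\rangle\le\langle f^2,K\psi/\psi\rangle$, shows that $\Lambda=\Lambda(\theta)$ is finite.

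The operator $\mathcal A=e^{\theta'}(\Lambda+\nu)^{-1}K$ preserves positivity and is self-adjoint on $L^2((\Lambda+\nu)M)$. By (1.2), its norm is at most $e^{\theta'-\theta}<1$. So the functions $\varphi_n=\sum_{l\le n}\mathcal A^l\psi$ are bounded in this space. They satisfy $\varphi_n\le\psi+\mathcal A\varphi_n$, and $s_n=\sup\varphi_n/\psi$ is finite.

Outside $\mathcal B$ we get $\varphi_n/\psi\le1+s_n/4$. On $\mathcal B$, split $\bar{\mathsf k}$ into a bounded part with compact support and a remainder whose integral against $\psi(v+\cdot)$ is small. The Cauchy–Schwarz inequality gives $\mathcal A\varphi_n\le C+s_n/4$ there. Hence $s_n\le C$, and $\varphi=\lim\varphi_n$ satisfies $\varphi=\psi+\mathcal A\varphi$. ∎

In the *Boltzmann tree*, a particle of velocity $v$ is replaced by two particles of velocities $v',v_*'$, at rate $(u\cdot\omega)_-M(v_*)\,dv_*\,d\omega$. Given $c_0,\mathsf R,T_1$, level $0$ is the root. Level $j+1$ consists of the particles alive at time $(j+1)T_1$ which descend from level $j$ through at least $c_0T_1$ branchings, with all velocities along the line of descent in $(-\mathsf R,\mathsf R)^d$. The following argument is the classical embedding method for first birth problems, see [1].

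**Lemma A.2 (Fast descendants).** *Let $0<c_0<c_*$. For every large integer $\mathsf R$ there are $T_1$ and $\pi>0$ such that, from any initial velocity in $(-\mathsf R,\mathsf R)^d$, all levels are nonempty with probability at least $\pi$.*

*Proof.* Cut the cube into dyadic cells $O_\alpha$ of side $2^{-\mathsf R}$. Put
$$\nu_\alpha=\sup_{O_\alpha}\nu,\qquad K_{\alpha\beta}=\Big(\int_{O_\beta}M\Big)\inf_{O_\alpha\times O_\beta}\frac{\mathsf k(v,v')}{M(v')}.$$
Let $\Lambda_{\mathsf R}(\theta)$ be the Perron eigenvalue of the matrix $\mathcal L_\theta=(e^\theta K_{\alpha\beta}-\nu_\alpha\delta_{\alpha\beta})$. It is analytic, convex and superlinear in $\theta$. The matrix is self-adjoint for the weights $\int_{O_\alpha}M$. Rayleigh's formula and the density of step functions show that $\Lambda_{\mathsf R}$ increases to $\Lambda$.

Since $\Lambda(0)>0$, the sets $\{\theta\ge0:\Lambda_{\mathsf R}(\theta)\le c_0\theta\}$ are compact and decrease to the empty set. They are thus empty for large $\mathsf R$. At the minimum point of $\Lambda_{\mathsf R}(\theta)/\theta$ we then have $\Lambda_{\mathsf R}'=\Lambda_{\mathsf R}/\theta>c_0$. For a slightly smaller $\theta$, convexity and analyticity give
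$$\Lambda_{\mathsf R}'(\theta)>c_0,\qquad \sigma:=\Lambda_{\mathsf R}(\theta)-\theta\Lambda_{\mathsf R}'(\theta)>0.$$

Consider the particles at time $t$ with exactly $n$ branchings and a line of descent in the cube. By Duhamel's formula, their mean number, starting from $v\in O_\alpha$, is at least the coefficient of $e^{n\theta}$ in $(e^{t\mathcal L_\theta}\mathbf 1)_\alpha$. Conjugating $\mathcal L_\theta-\Lambda_{\mathsf R}(\theta)$ by its Perron vector gives a finite Markov chain, for which $n/t\to\Lambda_{\mathsf R}'(\theta)$. So the mean number with $n\ge c_0t$ is at least $e^{(\sigma-o(1))t}$. Choose $T_1$ so that it exceeds $2$ for every $\alpha$.

Each particle of a level thus has a number $\mathsf n$ of successors with mean at least $2$. Its second moment is uniformly bounded, by comparison with a Yule process. For small $\pi>0$ it follows that $\mathbb E(1-\pi)^{\mathsf n}\le1-\pi$, whatever the velocity. If $\mathsf N_j$ is the size of level $j$, then $(1-\pi)^{\mathsf N_j}$ is a supermartingale. Extinction therefore has probability at most $1-\pi$. ∎
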